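# Entropy and the selection of Mather measures in potential MFG

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which long time regime of a non-monotone potential mean field game is chosen by a large finite population. Our main result gives the term of order $1/N$ in the ergodic constant of the $N$-particle problem. It is the maximum, over Mather measures, of twice the entropy minus the cost of Gaussian fluctuations. Optimal particle systems concentrate on the maximizers, and their correctors converge when the maximizer is unique. For the Hamiltonian $\frac12|p|^2$ this holds for every smooth coupling. For other quadratic Hamiltonians, and for general ones in the absence of entropy, it holds under a condition on the linearized system, which we show cannot be dropped. We also construct a game whose large population limit is chaotic.

## Introduction

Mean field games (MFG), due to Lasry and Lions [LL] and to Huang, Malhamé and Caines [HMC], describe large populations of small agents through the system
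$$
\begin{cases}
-\partial_tu-\Delta u+H(x,Du)=F(x,m),\\
\partial_tm=\Delta m+\operatorname{div}(mD_pH(x,Du)),
\end{cases}\qquad x\in\mathbb T^d. \tag{1}
$$
The game is *potential* when $F$ is the derivative of a function $\mathcal F$ of the measure. Then (1) is the optimality system for the minimization of
$$
\int_0^T\Big(\int H^*(x,\alpha_t)\,dm_t+\mathcal F(m_t)\Big)dt,\qquad \partial_tm=\Delta m+\operatorname{div}(m\alpha).
$$

If $F$ is monotone, solutions over long horizons approach a stationary one [CLLP]. Otherwise there may be several stationary solutions as well as periodic ones [CN], and minimizers may avoid all stationary solutions [Ma]. Cardaliaguet and Masoero [CM] built a weak KAM theory for this situation. The minimal cost per unit time is a constant $-\lambda$, and the regimes which achieve it are described by Mather measures. They also related this theory to the ergodic problem for $N$ particles,
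$$
-\sum_{i=1}^N\Delta_{x_i}v^N+\frac1N\sum_{i=1}^NH(x_i,ND_{x_i}v^N)=\mathcal F(m^N_{\bf x})+\lambda^N,\qquad m^N_{\bf x}=\frac1N\sum_i\delta_{x_i}, \tag{2}
$$
by showing that $\lambda^N\to\lambda$ and that subsequences of $v^N$ converge to correctors.

This leaves a basic question open. For each $N$ the optimal particle system is ergodic, so it has exactly one long time regime, while the mean field problem may have many. Which one does a large population follow? All Mather measures have the same cost, so the answer depends on the next term in the expansion of $\lambda^N$.

Quantitative results for non-convex mean field control concern a fixed horizon. Global algebraic rates are obtained in [DDJ, Mu], and the rate $1/N$ in [CJMS] in the region where the minimizer is unique and stable. Estimates uniform in the horizon are known for linear-quadratic models [BJ], and convergence for another class of ergodic problems is proved in [ADRU]. When $H=\frac12|p|^2$ and the interaction is pairwise, (2) is the ground state problem of a Bose gas. The next term is then Bogoliubov's correction, justified under non-degeneracy assumptions in [LNSS, NS, BS].

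The closest work is in finite dimension. For mechanical Lagrangians, and under several non-degeneracy assumptions, Anantharaman [An] proved that a vanishing viscosity selects Mather measures which maximize the entropy minus half the sum of the positive Lyapunov exponents. See [AIPS] for the selection of solutions and [TZ] for the rate of the ergodic constant. The form of our answer is inspired by [An], but the proof is different: here the dimension grows with $N$ and the noise on each particle does not vanish.

Our main results are Theorems 5.2, 5.3 and 5.4. To each orbit $\omega$ of the Aubry set we attach a number $e(\omega)$, the cost of optimally controlling the Gaussian fluctuations around $\omega$. Let $h(\mu)$ be the Kolmogorov–Sinai entropy of a Mather measure $\mu$. Theorem 5.2 states that
$$
\lambda^N=\lambda+\frac1N\max_\mu\Big(2h(\mu)-\int e\,d\mu\Big)+o\Big(\frac1N\Big). \tag{3}
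$$
It also states that, from any initial configuration and over any time $T\gg N$, the statistics of the optimal particle system accumulate only on maximizers. If the maximizer is unique, Theorem 5.3 shows that the whole sequence $v^N$ converges and identifies its limit.

For $H=\frac12|p|^2$ these results need only the smoothness of $\mathcal F$. Otherwise we assume that the Aubry set is *tame*: solutions of the linearized system with a small exponential growth rate grow subexponentially. This holds for any finite family of stationary solutions or travelling waves, however degenerate. Tameness gives $\lambda^N-\lambda=O(1/N)$ for every $H$. It gives (3) if $D_{pp}H=I$ or if the Mather measures have zero entropy. In the remaining case we obtain only upper and lower bounds of the form (3), with different weights on the entropy.

Theorem 5.4 provides two examples on the circle. In the first one, the stationary laws of the particle systems converge to a measure of positive entropy. In the second one, the Aubry set is not tame and (3) is false.

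The proof has two main ingredients. The first is that conditioning the particle system on a signal of entropy $S$ changes its cost by $O(S/N)$. Decomposing a law at a small entropy cost is a known approach to mean field approximation; see Eldan [El]. We use it to reduce the problem to a linear-quadratic one. However, locating the empirical measure within $N^{-1/2}$ costs a priori an entropy of order $\log N$ per unit time. The second ingredient brings this down to $h(\mu)$. A cheap signal forces the system to follow an almost exact solution of (1). Such solutions can be predicted from their past, which makes the signal cheaper still. This loop closes at a bounded entropy, and then gives the sharp constant.

The paper is organized as follows. Section 1 contains the assumptions and preliminary facts. Section 2 defines $e$ and bounds $\lambda^N$ from below. Sections 3 and 4 develop the two ingredients above. The main theorems are in Section 5. The criterion for tameness and the examples are proved in the Appendix.

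## 1. Assumptions and preliminary results

### 1.1 Notation and assumptions

Let $\mathcal P$ be the set of probability measures on $\mathbb T^d$. We fix $s=d+5$ and write $\|\cdot\|$ and $\|\cdot\|_+$ for the norms of $H^{-s}$ and $H^{2-s}$. The first one metrizes $\mathcal P$. Derivatives of order at most two of a measure are bounded in $\|\cdot\|_+$ by a multiple of its total variation.

Let $\mathbb H\subset H^{-s}$ be the subspace of zero mass, with dual $\mathbb H^*=H^s/\mathbb R$. The operator $J=(1-\Delta)^{-s}$ satisfies $\langle J\rho,\rho\rangle=\|\rho\|^2$ and maps $\mathcal P$ into a bounded subset of $C^{s+4}$.

**Assumptions.** They are those of [CM], with more regularity in space.

1. $H$ is smooth, $D_{pp}H$ is Lipschitz in $p$ uniformly in $x$, and for some $C>0$ and $\vartheta\in(0,1)$,
$$C^{-1}I\le D_{pp}H\le CI,\quad |D_xH|\le C(1+|p|),\quad |D_{xx}H|\le C(1+|p|)^{1+\vartheta},\quad|D_{xp}H|\le C(1+|p|)^\vartheta.$$
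2. $\mathcal F$ is $C^2$. Its derivatives $F=\delta\mathcal F/\delta m$ and $K=\delta^2\mathcal F/\delta m^2$ are smooth in the space variables, and all their space derivatives are jointly continuous.

We set $L=H^*$ and fix $c_\pm>0$ with $c_-I\le D_{aa}L\le c_+I$. We call the game *reversible* if $H=\frac12|p|^2$. The remainder $\mathcal R(m',m)=\mathcal F(m')-\mathcal F(m)-\langle F(\cdot,m),m'-m\rangle$ satisfies, uniformly and with $\rho=m'-m$,
$$
|\mathcal R(m',m)|\le C_F\|\rho\|^2,\qquad \mathcal R(m',m)=\tfrac12\langle K(m)\rho,\rho\rangle+o(\|\rho\|^2). \tag{1.1}
$$

We use two standard parabolic estimates.

**(P1)** Let $-\partial_tu-\Delta u+H(x,Du)=f$ on a time interval ending at $T$, with $\sup_t\|f_t\|_{C^{s+4}}\le C_0$. Then $\|Du_t\|_{C^{s+2}}\le C(C_0)$ for $t\le T-1$. The bound holds up to time $T$ if $\|u_T\|_{C^{s+4}}\le C_0$.

Indeed, the maximum $\Theta(t)$ of the eigenvalues of $D^2u_t$ controls $\|Du_t\|_\infty$ on the torus. The maximum principle gives $-\Theta'\le C-C^{-1}\Theta^2$ (compare [Ma, Lemma 1.3]), and Schauder estimates give the rest.

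**(P2)** Let $\sup_t\|\alpha_t\|_{C^{s+2}}\le C_0$ and $\mathcal L_t\rho=\Delta\rho+\operatorname{div}(\alpha_t\rho)$. On distributions of zero mass, the propagator $P_{t,r}$ of $\partial_t\rho=\mathcal L_t\rho$ has norm at most $Ce^{-\gamma_0(t-r)}$, for both $\|\cdot\|$ and $\|\cdot\|_+$. The constants $C,\gamma_0>0$ depend only on $C_0$.

This follows from Doeblin's condition and parabolic smoothing.

### 1.2 The Aubry set and its Jacobi fields

A pair $(m,\alpha)$ is admissible if $m$ is a continuous path in $\mathcal P$, $\alpha\in L^2(m)$ locally in time, and $\partial_tm=\Delta m+\operatorname{div}(m\alpha)$. For $\phi\in C(\mathcal P)$ we set
$$
\mathcal C_\phi(m,\alpha;t_1,t_2)=\int_{t_1}^{t_2}\Big(\int L(x,\alpha_t)\,dm_t+\mathcal F(m_t)+\lambda\Big)dt+\phi(m_{t_2})-\phi(m_{t_1}).
$$
We call $\phi$ a *sub-corrector* if $\mathcal C_\phi\ge0$ always. It is a *corrector* if, in addition, the infimum of $\mathcal C_\phi$ vanishes for every interval and every initial measure. A *calibrated curve* is a pair defined on $\mathbb R$ along which $\mathcal C_\phi\equiv0$ for some corrector. By [CM, Propositions 1.3 and 1.5], correctors and calibrated curves exist, and each calibrated curve comes from a classical solution of (1), with $\alpha=D_pH(x,Du)$.

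The *Aubry set* $\mathcal A$ is the set of pairs on $\mathbb R$ along which $\mathcal C_\phi\equiv0$ for every sub-corrector. We fix a convex combination $\psi$, with positive and rapidly decreasing weights, of a dense sequence of sub-correctors. A pair belongs to $\mathcal A$ if and only if $\mathcal C_\psi\equiv0$ along it.

By (P1) and the dual of (P2), the path $m$ of an element of $\mathcal A$ determines $Du$. We therefore view $\mathcal A$ as a subset of $\Omega=C(\mathbb R,\mathcal P)$. By (P1) it is compact, and it is invariant under the shifts $\sigma_t$. The functions $Du_0\in C^{s+1}$ and $\log m_0\in C^2$ depend continuously on $\omega\in\mathcal A$.

We call *Mather measures* the shift-invariant probability measures on $\mathcal A$, and denote their set by $\mathfrak M$. Each of them induces, through $\omega\mapsto(m_0,\alpha_0m_0)$, a Mather measure in the sense of [CM].

Let $\mu\in\mathfrak M$, let $\theta>0$, and let $\mathcal Q$ be a finite partition of $\mathcal P$ whose boundaries are negligible for the law of $m_0$. We write $h(\mu,\mathcal Q,\theta)$ for the entropy per unit time of the sequence of cells visited at the times $j\theta$. The supremum of these numbers is the Kolmogorov–Sinai entropy $h(\mu)$ of $\sigma_1$.

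Along $\omega\in\mathcal A$ we put $A_t=D_{pp}H(\cdot,Du_t)$ and $K_t=K(m_t)$. A *Jacobi field* is a solution $(\rho,v):\mathbb R\to\mathbb H\times\mathbb H^*$ of the linearized system
$$
-\partial_tv=\mathcal L_t^*v+K_t\rho,\qquad \partial_t\rho=\mathcal L_t\rho+\operatorname{div}(mADv). \tag{1.2}
$$
We write $|\rho|_\gamma=\sup_te^{-\gamma|t|}\|\rho_t\|$. For $\gamma<\gamma_0$, the Jacobi fields which are $O(e^{\gamma|t|})$ are the fixed points of
$$
(\mathcal T\rho)_t=\int_{-\infty}^tP_{t,r}\operatorname{div}(m_rA_rDv_r)\,dr,\qquad\text{where } v_t=\int_t^\infty P_{r,t}^*K_r\rho_r\,dr.
$$
By (P2),
$$
\|v_t\|_{\mathbb H^*}+\|(\mathcal T\rho)_t\|_++\|\partial_t(\mathcal T\rho)_t\|\le C\int e^{-\gamma_0|t-r|}\|\rho_r\|\,dr. \tag{1.3}
$$

**Definition 1.1.** An invariant subset of $\mathcal A$ is *tame* if there is $\gamma>0$ with the following property. For every $\eta>0$ there is $C_\eta$ such that every Jacobi field along this set which is $O(e^{\gamma|t|})$ satisfies $|\rho|_\eta\le C_\eta|\rho|_\gamma$.

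The property persists when $\gamma$ is decreased, so finite unions of tame sets are tame.

**Proposition 1.2.** *A stationary orbit in $\mathcal A$ is tame. In a translation invariant game, so is the set of translates of a stationary solution or of a travelling wave in $\mathcal A$. An orbit of period $p$ is tame if, for some complex $z$ with $|z|=1$, no nonzero bounded complex Jacobi field satisfies $\rho_{t+p}=z\rho_t$.*

The proof is in the Appendix.

### 1.3 The $N$-particle problem

A controlled system is a weak solution of $dX^i_t=-\alpha_t^idt+\sqrt2\,dW_t^i$ with square integrable drifts. Its empirical measure is $m^N_t$, and its cost on $[0,T]$ is
$$
\mathcal C^N_\phi=\mathbb E\Big[\int_0^T\Big(\frac1N\sum_iL(X^i_t,\alpha^i_t)+\mathcal F(m^N_t)+\lambda\Big)dt+\phi(m^N_T)-\phi(m_0^N)\Big].
$$
Itô's formula and (2) give
$$
\mathcal C^N_\phi\ge(\lambda-\lambda^N)T+\mathbb E\big[v^N(X_0)-\phi(m_0^N)-v^N(X_T)+\phi(m^N_T)\big], \tag{1.4}
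$$
with equality for the *optimal system* $\alpha^i=D_pH(X^i,ND_{x_i}v^N)$.

We normalize $\int v^N=0$. By [CM, Lemmas 3.2, 3.3 and Proposition 3.4], $v^N$ and $N\sum_i|D_{x_i}v^N|^2$ are uniformly bounded. Moreover, every subsequence has a further subsequence along which $\sup_{\bf x}|v^N({\bf x})-V(m^N_{\bf x})|\to0$ for some corrector $V$.

For the optimal system, $m^N$ is therefore the sum of a uniformly Lipschitz process and a martingale with quadratic variation $O(t/N)$. Hence, for all $\delta,n>0$ and uniformly in $t$,
$$
\mathbb P\big(\|m^N_r-m^N_{r'}\|>C|r-r'|+\delta\ \text{ for some }r,r'\in[t,t+n]\big)=O(N^{-4}). \tag{1.5}
$$
Applying (1.4) to independent particles which follow a calibrated curve, and using (1.1), we also get
$$
N(\lambda^N-\lambda)\ge-C. \tag{1.6}
$$

Next we compare an arbitrary controlled system with a solution $(u,m)$ of (1) in which $F$ is replaced by $F+f_t$. Put
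$$\alpha=D_pH(x,Du),\qquad B(x,a)=L(x,a)+H(x,Du)-a\cdot Du\ge\tfrac{c_-}2|a-\alpha|^2,$$
and
$$
a^i=\alpha^i-\alpha(X^i),\qquad\xi=\sqrt N(m^N-m),\qquad\ell=\sum_iB(X^i,\alpha^i)+N\mathcal R(m^N,m). \tag{1.7}
$$
By Itô's formula,
$$
d\xi=\mathcal L_t\xi\,dt+\frac1{\sqrt N}\sum_i\operatorname{div}(a^i\delta_{X^i})\,dt+dM,\qquad dM=-\sqrt{\tfrac2N}\sum_i\operatorname{div}(\delta_{X^i}dW^i). \tag{1.8}
$$
Applied to $\langle u_t,m^N_t-m_t\rangle$, it also gives
$$
\mathcal C_0^N-\mathcal C_0(m,\alpha;0,T)=\mathbb E\Big[\int_0^T\Big(\frac{\ell_t}N-\langle f_t,m^N_t-m_t\rangle\Big)dt-\big[\langle u_t,m^N_t-m_t\rangle\big]_0^T\Big]. \tag{1.9}
$$

Fix now a deterministic initial configuration, and let $\mathbb W$ be the law of the system without drift. By Föllmer's theorem [Fö], a law $\mathbb Q$ with finite relative entropy with respect to $\mathbb W$ has a drift $\alpha^{\mathbb Q}$ in its own filtration, and this entropy equals $\frac14\mathbb E\int_0^T\sum_i|\alpha^{\mathbb Q,i}|^2dt$. We write $\mathcal C^N_\phi(\mathbb Q)$ for the corresponding cost. A drift in a larger filtration has conditional expectation $\alpha^{\mathbb Q}$, and so costs at least as much.

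We denote Shannon entropy by $\mathsf S$ and mutual information by $\mathsf I$.

**Lemma 1.3.** *Let $X$ have law $\mathbb Q$, and conditional law $\mathbb Q_Y$ given a random variable $Y$. If the relative entropy of $\mathbb Q_Y$ is integrable, then*
$$
2c_-\mathsf I(Y;X)\le N\big(\mathbb E\,\mathcal C^N_\phi(\mathbb Q_Y)-\mathcal C^N_\phi(\mathbb Q)\big)\le2c_+\mathsf I(Y;X).
$$

*Proof.* The process $\beta=\alpha^{\mathbb Q_Y}-\alpha^{\mathbb Q}$ is centered given the past of $X$. The mutual information is the mean relative entropy of $\mathbb Q_Y$ minus that of $\mathbb Q$, so it equals $\frac14\mathbb E\int\sum_i|\beta^i|^2dt$. Expand $L$ around $\alpha^{\mathbb Q}$. The linear term has zero mean, and the remainder lies between $\frac{c_-}2|\beta^i|^2$ and $\frac{c_+}2|\beta^i|^2$. ∎

## 2. A linear-quadratic problem

In this section we define the cost of fluctuations and use it to build nearly optimal controls. For $\omega\in\mathcal A$, $\kappa\in[0,1]$, $\rho_0\in\mathbb H$ and $a\in L^2(\mathbb R_+\times\mathbb T^d)$, let
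$$
Q^\kappa_\omega(\rho_0,a)=\int_0^\infty\Big(\int A_t^{-1}a\cdot a\,dm_t+\langle K_t\rho_t,\rho_t\rangle+\kappa\|\rho_t\|^2\Big)dt,\qquad\partial_t\rho=\mathcal L_t\rho+\operatorname{div}(ma).
$$
By (P2) this is a bounded quadratic form.

**Lemma 2.1.** *For $\kappa>0$ there are symmetric operators $R^\kappa_\omega:\mathbb H\to\mathbb H^*$, uniformly bounded and strongly continuous in $\omega$, such that $\min_aQ^\kappa_\omega(\rho_0,a)=\langle R_\omega^\kappa\rho_0,\rho_0\rangle$. Set $R_t=R^\kappa_{\sigma_t\omega}$. The optimal feedback is $a=A_tD(R_t\rho)$, and its propagator $U_{t,r}$ decays exponentially, uniformly in $\omega$. If $\rho\in\mathbb H$ and $\|\rho\|_+<\infty$, then, with $\zeta=D(R_t\rho)$,*
$$
\frac d{dt}\langle R_t\rho,\rho\rangle+2\langle R_t\rho,\mathcal L_t\rho\rangle-\int A_t\zeta\cdot\zeta\,dm_t+\langle K_t\rho,\rho\rangle+\kappa\|\rho\|^2=0. \tag{2.1}
$$

*Proof.* Let $a$ be smooth with compact support, and let $m^\varepsilon$ start from $m_0$ with drift $\alpha+\varepsilon a$. Then $m^\varepsilon_T-m_T\to0$ exponentially. The cost $\mathcal C_\psi$ is nonnegative along $m^\varepsilon$ and vanishes along $m$. Computing as in (1.9) and letting $T\to\infty$, we get
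$$
0\le\int_0^\infty\Big(\int B(x,\alpha+\varepsilon a)\,dm^\varepsilon+\mathcal R(m^\varepsilon,m)\Big)dt=\frac{\varepsilon^2}2Q^0_\omega(0,a)+o(\varepsilon^2).
$$
So $Q^0_\omega(0,\cdot)\ge0$. We also have $Q^0_\omega(0,a)\ge c\|a\|_{L^2}^2-C\int\|\rho_t\|^2dt$. A convex combination of the two bounds gives $Q^\kappa_\omega(0,a)\ge c_\kappa\|a\|^2_{L^2}$.

The minimizer is therefore unique, linear in $\rho_0$, and bounded by $C_\kappa\|\rho_0\|$. The operators which represent $Q^\kappa_\omega$ are strongly continuous in $\omega$. By coercivity, so are the minimizer and $R^\kappa_\omega$.

The optimality condition is $a=ADv$, where $v_t=\int_t^\infty P^*_{r,t}(K_r+\kappa J)\rho_r\,dr$. Dynamic programming gives $v_t=R_t\rho_t$. Differentiating the remaining cost $\langle R_t\rho_t,\rho_t\rangle$ along an optimal path gives (2.1).

Finally, the bound on $a$ and (P2) show that $\|U_{t,r}\|\le C_\kappa$ and $\int_r^\infty\|U_{t,r}\rho\|^2dt\le C_\kappa\|\rho\|^2$. Hence $(t-r)\|U_{t,r}\|^2\le C_\kappa$, which implies exponential decay. ∎

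We define
$$
e_\kappa(\omega)=\sum_{j=1}^d\int\langle R^\kappa_\omega\,\partial_j\delta_x,\partial_j\delta_x\rangle\,m_0(dx),\qquad e(\omega)=\lim_{\kappa\downarrow0}e_\kappa(\omega).
$$
The functions $e_\kappa$ are continuous, uniformly bounded from above, and decrease to $e$.

**Proposition 2.2.** *For every $\mu\in\mathfrak M$,*
$$\liminf_{N\to\infty}N(\lambda^N-\lambda)\ge2c_-h(\mu)-\int e\,d\mu.$$

*Proof.* Fix $\kappa>0$ and an initial configuration. Below, $o(1)$ refers to $N\to\infty$ and is uniform in $\omega$, in $T$ and in $t\ge N$.

*Following one orbit.* For $\omega\in\mathcal A$ we use the notation (1.7), with $f=0$, and choose
$$
a^i_t=N^{-1/2}(A_t\zeta_t)(X^i_t),\qquad\zeta_t=D(R_t\hat\xi_t),\qquad\hat\xi_t=\int_0^tU_{t,r}\,dM_r.
$$
The system for $(X,\hat\xi)$ has locally Lipschitz coefficients with linear growth, so it is well posed. Since $U$ decays exponentially, all moments of $\|\hat\xi_t\|$ are uniformly bounded. By (1.8) and (P2), the $L^p$ norms of $\|\xi_t\|_+$ are $O(1+\sqrt Ne^{-\gamma_0t})$. Therefore
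$$
\xi_t-\hat\xi_t=P_{t,0}\xi_0+N^{-1/2}\int_0^tP_{t,r}\operatorname{div}(\xi_rA_r\zeta_r)\,dr
$$
is $o(1)$ in every $L^p$.

Let $q_t(\rho)$ be the integrand of $Q^\kappa_\omega$ under the optimal feedback. Taylor's formula gives $\mathbb E\ell_t\le\frac12\mathbb Eq_t(\hat\xi_t)+o(1)$. Since $\int_r^\infty q_t(U_{t,r}\rho)\,dt=\langle R_r\rho,\rho\rangle$, Itô's isometry yields
$$
\frac12\int_0^T\mathbb Eq_t(\hat\xi_t)\,dt=\mathbb E\int_0^T\sum_j\int\langle R_r\partial_j\delta_x,\partial_j\delta_x\rangle\,m^N_r(dx)\,dr+O(1).
$$
By (1.9), the law $\mathbb Q_\omega$ of this system satisfies
$$
N\mathcal C^N_0(\mathbb Q_\omega)\le\int_0^Te_\kappa(\sigma_t\omega)\,dt+o(1)T+C_N.
$$

*Forgetting the orbit.* Draw $\omega$ according to $\mu$ and let $\mathbb Q=\int\mathbb Q_\omega\,d\mu$. By (1.4) and Lemma 1.3,
$$
N(\lambda-\lambda^N)T\le T\int e_\kappa\,d\mu-2c_-\mathsf I(\omega;X)+o(1)T+C_N.
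$$
Take $(\mathcal Q,\theta)$ as in Section 1.2. For $t\ge N$, the measures $m^N_t$ and $m_t$ lie in the same cell with probability $1-o(1)$. Fano's inequality gives
$$\mathsf I(\omega;X)\ge T\big(h(\mu,\mathcal Q,\theta)-o(1)\big)-C_N.$$
We let $T\to\infty$ and then $N\to\infty$. Finally we take the supremum over $(\mathcal Q,\theta)$ and let $\kappa\to0$. ∎

## 3. Conditioning the $N$-particle system

From here through Section 5.2, $X$ is the optimal system, started from an arbitrary deterministic configuration, and $T=T_N\ge N$. Paths on $[0,T]$ are extended by constants. We write $\mathbf E[Z]=\frac1T\int_0^T\mathbb EZ_t\,dt$, and $\mathbf P$ for the associated probability. We set
$$
\mu^N=\frac1T\int_0^T\operatorname{Law}(m^N_{t+\cdot})\,dt.
$$
By (1.5) these measures are tight on $\Omega$, and their limit points are shift-invariant.

A *signal* is a function $Y$ of $X_{[0,T]}$ with finitely many values. Given a signal, put $\bar m_t=\mathbb E[m^N_t\mid Y]$. This path need not have a smooth drift, so we replace it by a nearby one which does. Let $\Lambda\ge\Lambda_0:=2C_F+1$. For each value of $Y$, choose a solution of
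$$
\begin{cases}
-\partial_tu-\Delta u+H(x,Du)=F(x,m)+\Lambda J(m-\bar m),& u_T=\Lambda J(m_T-\bar m_T),\\
\partial_tm=\Delta m+\operatorname{div}(mD_pH(x,Du)),& m_0=m^N_0.
\end{cases} \tag{3.1}
$$
It exists by Schauder's fixed point theorem. Estimates (P1) and (P2) apply to it, with constants depending only on $\Lambda$.

We define $a^i,\xi,\ell$ by (1.7), using the drift of the conditional law $\mathbb Q_Y$. We also set $\mathfrak d_t=\mathcal C_\psi(m,\alpha;t,(t+1)\wedge T)\ge0$, and
$$
\mathcal H(Y)=\frac{\mathsf S(Y)}T,\qquad\mathcal V(Y)=N\,\mathbf E\|m^N-\bar m\|^2,\qquad\mathcal D(Y,\Lambda)=\mathbf E\Big[\sum_i|a^i|^2+N\Lambda\|m-\bar m\|^2+N\mathfrak d\Big].
$$
Thus $\mathcal H$ is the entropy of the signal per unit time, $\mathcal V$ is the remaining variance, and $\mathcal D$ measures the deviation from the mean field dynamics.

Lemma 1.3 and (1.9) give, for every $\phi\in C(\mathcal P)$,
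$$
\begin{aligned}
\frac NT\mathcal C^N_\phi+2c_+\mathcal H(Y)\ge{}&\mathbf E\big[\ell+N\Lambda\|m-\bar m\|^2\big]\\
&+\frac NT\mathbb E\big[\mathcal C_\phi(m,\alpha;0,T)+\Lambda\|m_T-\bar m_T\|^2+\phi(m^N_T)-\phi(m_T)\big].
\end{aligned} \tag{3.2}
$$
Take $\phi=\psi$ and use equality in (1.4), together with
$$\int_0^T\mathfrak d_t\,dt\le\mathcal C_\psi(m,\alpha;0,T),\qquad \ell\ge\frac{c_-}2\sum_i|a^i|^2-C_F\|\xi\|^2,\qquad\mathbf E\|\xi\|^2=\mathcal V+N\mathbf E\|m-\bar m\|^2.$$
We obtain, with $c,C$ independent of $\Lambda$,
$$
N(\lambda^N-\lambda)+c\,\mathcal D(Y,\Lambda)\le C+2c_+\mathcal H(Y)+C_F\mathcal V(Y). \tag{3.3}
$$
Moreover, since $\xi_0=0$, (1.8) and (P2) give
$$
\mathbb E\|\xi_t\|_+^2\le C_\Lambda\Big(1+\int_0^te^{-\gamma_0(t-r)}\,\mathbb E\sum_i|a^i_r|^2\,dr\Big). \tag{3.4}
$$

The next lemma shows that it is enough to observe finitely many Fourier modes at discrete times.

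**Lemma 3.1.** *There are a projection $\Pi$ onto finitely many Fourier modes and a step $\theta>0$ such that every signal satisfies*
$$
N|\lambda^N-\lambda|+\mathcal D(Y,\Lambda_0)+\mathcal V(Y)\le C\big(1+\mathcal H(Y)+\mathcal W(Y)\big),
$$
*where $\mathcal W(Y)=N\,\mathbf E\|\Pi(m^N-\bar m)_{[t]}\|^2$ and $[t]=\theta\lfloor t/\theta\rfloor$.*

*Proof.* We have $\sqrt N(m^N-\bar m)=\xi-\mathbb E[\xi\mid Y]$, and centering decreases second moments. So
$$
\mathcal V\le3\,\mathbf E\|(1-\Pi)\xi_t\|^2+3\,\mathbf E\|\xi_t-\xi_{[t]}\|^2+3\mathcal W.
$$
Given $\varepsilon>0$, choose $\Pi$ with $\|(1-\Pi)\xi\|\le\varepsilon\|\xi\|_+$. By (1.8) and (3.4), the first two terms are at most $C(\varepsilon^2+\theta^2)(1+\mathcal D)+C\theta$. For small $\varepsilon$ and $\theta$, the multiple of $\mathcal D$ is absorbed by the left side of (3.3). We conclude with (1.6). ∎

The lemma remains true if $\Pi$ is enlarged.

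Call $t$ an *$\varepsilon$-good* time if $[t-1/\varepsilon,t+1/\varepsilon]\subset[0,T]$ and some $\omega\in\mathcal A$ satisfies
$$
\|m_{t+r}-m^\omega_r\|+\|Du_{t+r}-Du^\omega_r\|_{C^s}\le\varepsilon\qquad\text{for }|r|\le1/\varepsilon.
$$
This property depends only on $Y$.

**Lemma 3.2.** *We have $\mathbf P(t\text{ is not }\varepsilon\text{-good})\le C_{\Lambda,\varepsilon}\big(1+\mathcal D(Y,\Lambda)\big)/N$.*

*Proof.* Consider time translates of solutions of (3.1), on intervals exhausting $\mathbb R$, for which $\|m-\bar m\|^2+\mathfrak d\to0$ in $L^1_{\rm loc}$. By (P1), a subsequence converges locally uniformly to a solution of (1) with $\mathcal C_\psi\equiv0$, that is, to an element of $\mathcal A$.

Hence there is $n=n(\Lambda,\varepsilon)$ such that $t\in[n,T-n]$ is good whenever $\int_{t-n}^{t+n}(\|m-\bar m\|^2+\mathfrak d)\le1/n$. We conclude by Markov's inequality and $T\ge N$. ∎

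For $Z\in\mathbb R^k$, let $[Z]_r$ be a nearest point of $r\mathbb Z^k$. We identify the range of $\Pi$ with a Euclidean space and define
$$
Y^0=\big([\Pi m^N_{j\theta}]_{1/\sqrt N}\big)_{0\le j\le T/\theta}.
$$

**Proposition 3.3.** *For $N\ge2$ we have $-C\le N(\lambda^N-\lambda)\le C\log N$. Every limit point of $\mu^N$ belongs to $\mathfrak M$.*

*Proof.* Since $\mathcal W(Y^0)\le C$ and $\mathcal H(Y^0)\le C\log N$, the bounds follow from Lemma 3.1 and (1.6). The same lemma gives $\mathbf E\|m^N-m\|^2\to0$. By (1.5), the averaged laws of $m_{t+\cdot}$ therefore have the same limits as $\mu^N$. These limits are carried by $\mathcal A$, by Lemma 3.2. ∎

## 4. On the entropy of the $N$-particle system

In this section the game is reversible or $\mathcal A$ is tame. Our aim is the following statement.

**Proposition 4.1.** *The sequence $N(\lambda^N-\lambda)$ is bounded. Suppose that $\mu^N\to\mu$ along a subsequence. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for every $\delta>0$, there are signals $Y=Y_N$ with*
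$$
\limsup\mathcal H(Y)\le h(\mu)+\varepsilon,\qquad\limsup\mathcal V(Y)\le C_\varepsilon,\qquad\sup_t\mathbb P(\|m^N_t-\bar m_t\|>\delta)=O(N^{-4}).
$$

We write $\operatorname{Var}(Z\mid Y)=\mathbb E|Z-\mathbb E[Z\mid Y]|^2$. Since Gaussian laws maximize entropy at given variance, every $\mathbb R^k$-valued $Z$ satisfies
$$
\mathsf S([Z]_r\mid Y)\le\frac k2\log\big(C+Cr^{-2}\operatorname{Var}(Z\mid Y)\big). \tag{4.1}
$$

An *itinerary* $\mathcal I$ is the list of the cells of a finite partition $\mathcal Q$ which contain $m^N_t$ at the times of a grid $(t_0+\theta'\mathbb Z)\cap[0,T]$. Its *mesh* is the maximum of $\theta'$ and of the diameters of the cells.

Let $\delta>0$. By (1.5), if the mesh is small enough, then $m^N_t$ lies within $\delta/3$ of a function of $\mathcal I$, except with probability $O(N^{-4})$. Any signal which contains $\mathcal I$ then has the last property in Proposition 4.1.

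**Lemma 4.2.** *If $\mu^N\to\mu$, there are itineraries of arbitrarily small mesh with $\limsup\mathcal H(\mathcal I)\le h(\mu)$.*

*Proof.* We follow Misiurewicz's proof of the variational principle [Wa]. Take $(\mathcal Q,\theta')$ as in Section 1.2. Cut the itinerary into words of length $n$ and average over $t_0\in[0,n\theta')$. Subadditivity and concavity give
$$
\inf_{t_0}\mathcal H(\mathcal I)\le\frac1{n\theta'}\mathsf S_{\mu^N}(\text{word of length }n)+O(n/T).
$$
Let $N\to\infty$ and then $n\to\infty$. The right side tends to $h(\mu,\mathcal Q,\theta')\le h(\mu)$. ∎

It remains to show that no entropy is created between the scale of the mesh and the scale $N^{-1/2}$. In the rest of this section $\Lambda=\Lambda_0$, and $\gamma\le\gamma_0/2$.

Suppose first that $\mathcal A$ is tame. For a Jacobi field which is $O(e^{\gamma|t|})$, the bound $|\rho|_{\gamma/2}\le C|\rho|_\gamma$ shows that the supremum defining $|\rho|_\gamma$ is attained in a fixed bounded interval. On this interval, (1.3) bounds $\|\rho_t\|_+$ and $\|\partial_t\rho_t\|$ by $C|\rho|_\gamma$. So, after enlarging $\Pi$, there are finitely many times $r_j\in[-\tau_0,\tau_0]$ such that all these fields satisfy
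$$
|\rho|_\gamma\le2|O\rho|,\qquad O\rho:=(\Pi\rho_{r_j})_j\in\mathbb R^k. \tag{4.2}
$$

Consider now two solutions $(u^1,m^1)$ and $(u^2,m^2)$ of (3.1), corresponding to two values of a signal. Put $\rho=m^1-m^2$ and define a residual $\mathfrak r\ge0$ by
$$
\mathfrak r_t^2=\sum_{j=1,2}\big(\|m^j_t-\bar m^j_t\|^2+\mathfrak d_t^j\big)+\mathbf 1_{\{\|\rho_t\|>\delta\}}\quad\text{on }[0,T],\qquad\mathfrak r_t=1\quad\text{elsewhere}.
$$

**Lemma 4.3.** *Let $\mathcal A$ be tame. For all $\eta,\tau>0$ there are $\delta>0$ and $C_{\eta,\tau}$ such that, whenever $|r-t|\le2\tau$,*
$$
\|\rho_r\|^2\le5C_\eta^2e^{4\eta\tau}|O\rho_{t+\cdot}|^2+C_{\eta,\tau}\int e^{-\gamma|t'-t|}\mathfrak r_{t'}^2\,dt'.
$$

*Proof.* Subtract the two systems. The difference $v=u^1-u^2$ solves a linear equation with drift $\int_0^1D_pH(x,Du^2+yDv)\,dy$. As in (1.3), we obtain on $[0,T]$
$$
\|v_t\|_{\mathbb H^*}+\|\rho_t\|_++\|\partial_t\rho_t\|\le C\int e^{-\gamma_0|t-t'|}\big(\|\rho_{t'}\|+\mathfrak r_{t'}\big)dt'. \tag{4.3}
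$$
The boundary data are accounted for by the value $\mathfrak r=1$ outside $[0,T]$.

Suppose that the statement fails for $\delta=1/n$ and $C_{\eta,\tau}=n$. Translate time so that $t=0$, and call the counterexamples $\rho^n$. Let $D_n=|\rho^n|_{\gamma/2}$, attained at $t_n$. Then $\int e^{-\gamma|t|}(\mathfrak r^n_t)^2dt=o(D_n^2)$, and consequently
$$
\int e^{-\gamma|t|}(\mathfrak r^n_{t_n+t})^2\,dt=o\big(\|\rho^n_{t_n}\|^2\big). \tag{4.4}
$$
In particular the left side tends to zero. As in Lemma 3.2, both solutions, shifted by $t_n$, converge along a subsequence to elements of $\mathcal A$. The indicator in $\mathfrak r$ forces the two limits to coincide.

By (4.3) and (4.4), $\rho^n_{t_n+\cdot}/\|\rho^n_{t_n}\|$ converges locally uniformly, along a subsequence, to a Jacobi field $\hat\rho$ along this limit. It satisfies $\|\hat\rho_0\|=1$ and
$$
\|\hat\rho_t\|\le\liminf_ne^{\gamma(|t_n+t|-|t_n|)/2}\le e^{\gamma|t|/2}.
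$$

Suppose that $t_n\to+\infty$. Then $\|\hat\rho_t\|\le e^{\gamma t/2}$ on all of $\mathbb R$. For $y>0$, the shifted field $\hat\rho_{\cdot-y}$ has $|\cdot|_\gamma\le e^{-\gamma y/2}$ and $|\cdot|_{\gamma/4}\ge e^{-\gamma y/4}$. For large $y$ this contradicts tameness. The case $t_n\to-\infty$ is symmetric.

So $t_n$ is bounded, and $\rho^n/D_n$ converges along a subsequence to a nonzero Jacobi field $\rho$. By (4.2) and tameness, $O\rho\ne0$ and
$$\sup_{|r|\le2\tau}\|\rho_r\|^2\le4C_\eta^2e^{4\eta\tau}|O\rho|^2.$$
This contradicts the choice of $\rho^n$. ∎

We apply this to the solutions of (3.1) associated with $Y^0$. Put $\mathcal D^0=\mathcal D(Y^0,\Lambda_0)$ and $Z_t=O\,m^N_{t+\cdot}$. In the reversible case we take $O\rho=\Pi\rho_0$ and $\tau_0=1$.

**Lemma 4.4.** *There is a function $g$ with $g_r\le e^{\gamma|r-t|}g_t$ and $\frac1T\int_0^Tg_t\,dt\le C(1+\mathcal D^0)/N$ for which the following holds. Let $\eta>0$ and $\tau\ge\tau_0$. If a signal $Y$ contains an itinerary whose mesh is small enough, depending on $\eta$ and $\tau$, then*
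$$
\operatorname{Var}(\Pi m^N_r\mid Y)\le C'_\eta e^{4\eta\tau}\operatorname{Var}(Z_t\mid Y)+C_{\eta,\tau}\,g_t\qquad\text{for }|r-t|\le2\tau.
$$

*Proof.* Let
$$G_t=\mathbb E\Big[\frac1N\Big(1+\sum_i|a^i_t|^2\Big)+\|m_t-\bar m_t\|^2+\mathfrak d_t\Big]\ \text{ on }[0,T],\qquad G_t=1\ \text{ elsewhere},$$
and let $g=e^{-\gamma|\cdot|}*G$. This function has the two stated bounds. By (3.4),
$$
\mathbb E\|m^N_t-m_t\|^2\le C\,(e^{-\gamma_0|\cdot|}*G)_t\le Cg_t. \tag{4.5}
$$

*The tame case.* Take two copies of $X$ which are conditionally independent given $Y$. Each copy has its own value of $Y^0$, hence its own solution of (3.1). The copies have the same itinerary, so their empirical measures at a given time are within $2\delta/3$, except with probability $O(N^{-4})$.

By (4.5) and Chebyshev's inequality, $\mathbb E\int e^{-\gamma|t'-t|}\mathfrak r^2_{t'}\,dt'\le C_\delta g_t$. We take expectations in Lemma 4.3, and use (4.5) to replace $m^1,m^2$ by the two empirical measures. This gives the claim, since the mean square difference of two conditionally independent copies is twice the conditional variance.

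*The reversible case.* Put $w=\alpha+D\log m$, so that $\partial_tm=\operatorname{div}(mw)$. For $t>0$,
$$
\frac12\int|\alpha|^2dm=\frac12\int|w|^2dm+\frac12\int|D\log m|^2dm+\frac d{dt}\int m\log m. \tag{4.6}
$$
A constant path $m$ with drift $-D\log m$ is admissible, so $\frac12\int|D\log m|^2dm+\mathcal F(m)+\lambda\ge0$. Also $\int m_t\log m_t$ is bounded for $t\ge1$, and $\|\partial_tm\|$ is bounded at all times. Therefore
$$
\int_0^T\|\partial_tm\|^2dt\le C\big(1+\mathcal C_\psi(m,\alpha;0,T)\big)\le C\Big(1+\int_0^T\mathfrak d_t\,dt\Big).
$$
We may thus add $\mathbb E\|\partial_tm\|^2$ to $G$ without changing the bounds on $g$. Then (4.5) gives $\mathbb E\|m^N_r-m^N_t\|^2\le C_\tau g_t$, and the claim follows. ∎

*Proof of Proposition 4.1.* Fix $\eta>0$, $\tau\ge\tau_0$, $\beta\ge1$ and an itinerary $\mathcal I$ of small mesh. Consider
$$
Y=\Big(\mathcal I,\ \big([Z_{j\tau}]_{\beta/\sqrt N}\big)_{0\le j\le T/\tau}\Big).
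$$
Given $\mathcal I$ and $[Z_{j\tau}]_{\beta/\sqrt N}$, the variance of $Z_{j\tau}$ is at most $k\beta^2/N$. Lemma 4.4 then bounds the conditional variance of $Z_{(j+1)\tau}$, and that of $\Pi m^N_r$ for $r\in[j\tau,(j+1)\tau]$. By the chain rule, (4.1) and Jensen's inequality,
$$
\mathcal H(Y)\le\mathcal H(\mathcal I)+\frac k{2\tau}\log\Big(C''_\eta e^{4\eta\tau}+C_{\eta,\tau}\frac{1+\mathcal D^0}{\beta^2}\Big)+o(1),\qquad\mathcal W(Y)\le C_{\eta,\tau}(\beta^2+\mathcal D^0). \tag{4.7}
$$
The constants do not depend on $\mathcal I$.

First fix any admissible choice of the parameters. By (4.1),
$$\mathcal H(Y^0)\le\mathcal H(Y)+C\log\big(C+C\mathcal W(Y)\big)+o(1).$$
Lemma 3.1 and (4.7) then give
$$
\mathcal D^0\le C\big(1+\mathcal H(Y^0)\big)\le C+C\log(1+\mathcal D^0).
$$
So $\mathcal D^0$ and $\mathcal H(Y^0)$ are bounded. By Lemma 3.1, $N(\lambda^N-\lambda)$ is bounded. Proposition 2.2 now shows that $h(\mu)<\infty$.

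Next choose $\eta$ small, then $\tau$ large, then $\beta$ large, so that the logarithmic term in (4.7) is at most $\varepsilon$. Take $\mathcal I$ from Lemma 4.2, with mesh as small as $\eta$, $\tau$ and $\delta$ require. The bounds on $\limsup\mathcal H(Y)$ and $\mathcal W(Y)$ do not depend on $\delta$. By Lemma 3.1, neither does the bound on $\limsup\mathcal V(Y)$. ∎

## 5. The large population behavior of potential MFG

### 5.1 Expansion of $\lambda^N$

We first prove the converse of Proposition 2.2. We keep track of the boundary terms, which are needed in Section 5.2.

**Proposition 5.1.** *Let the game be reversible or $\mathcal A$ be tame. Suppose that $T_N\ge N$ and that $\mu^N\to\mu$ along a subsequence. Then, along this subsequence and for every sub-corrector $\phi$,*
$$
\liminf\frac NT\,\mathcal C^N_\phi\ge\int e\,d\mu-2c_+h(\mu).
$$

*Proof.* We fix parameters $\varepsilon,\kappa,\Lambda,n,\varepsilon',\delta$ in this order, with $\varepsilon'\le1/n$, and use the signals of Proposition 4.1. By (3.3), for large $N$,
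$$
\mathcal D(Y,\Lambda)+\mathbf E\|\xi\|^2\le C_1,
$$
where $C_1$ depends only on $\varepsilon$ and $\mu$. In view of (3.2), we need a lower bound on $\mathbf E\ell$.

*Good times.* Condition on $Y$. Let $t$ be $\varepsilon'$-good, with associated orbit $\omega$. For $r\in[t,t+n]$ put $R_r=R^\kappa_{\sigma_{r-t}\omega}$ and $\zeta=D(R_r\xi_r)$. Fenchel's inequality gives, for every $q\in\mathbb R^d$ and at the point $x=X^i$,
$$
B(x,\alpha^i)-a^i\cdot q\ge-\big(H(x,Du+q)-H(x,Du)-\alpha\cdot q\big).
$$
We take $q=N^{-1/2}\zeta(X^i)$, for which $|q|\le C_\kappa\|m^N-m\|$, and sum over $i$:
$$
\sum_iB(X^i,\alpha^i)-\frac1{\sqrt N}\sum_ia^i\cdot\zeta(X^i)\ge-\frac12\int A^\omega\zeta\cdot\zeta\,dm^N-C_\kappa\big(\varepsilon'+\|m^N-m\|\big)\|\xi\|^2.
$$
We now apply Itô's formula to $\frac12\langle R_r\xi_r,\xi_r\rangle$, using (1.8) and (2.1). The quadratic variation contributes $\sum_j\int\langle R_r\partial_j\delta_x,\partial_j\delta_x\rangle\,m_r^N(dx)$. The difference between the generators along $m$ and along $\omega$ contributes at most $C_\kappa\varepsilon'\|\xi\|_+^2$. The terms in $A^\omega$ cancel against the last display, and the term in $K$ cancels against $N\mathcal R(m^N,m)$ by (1.1), up to small multiples of $\|\xi\|^2$. Thus, up to a martingale,
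$$
\begin{aligned}
\ell_r\,dr+\tfrac12d\langle R_r\xi_r,\xi_r\rangle\ge\Big(&e_\kappa(\sigma_{r-t}\omega)-\tfrac\kappa2\|\xi_r\|^2-C_\kappa\varepsilon'\|\xi_r\|_+^2\\
&-\varpi\big(\varepsilon'+\|m^N_r-m_r\|\big)\big(1+\|\xi_r\|^2\big)\Big)dr,
\end{aligned} \tag{5.1}
$$
where $\varpi$ is a bounded modulus of continuity depending only on $\kappa$. We integrate (5.1) over $[t,t+n]$. The boundary terms are at most $C_\kappa(\|\xi_t\|^2+\|\xi_{t+n}\|^2)$.

When $t$ is not good, we only use $\ell_r\ge-C_F\|\xi_r\|^2$.

*Exceptional times.* Let $r$ be uniform on $[0,T]$, and let $r-t$ be independent and uniform on $[0,n]$. Let $\mathcal N$ be the event that $t$ is not good or $\|m^N_r-m_r\|>\varepsilon'$. By Lemma 3.2 and Chebyshev's inequality, $\mathbf P(\mathcal N)\le C_2/N$, where $C_2$ does not depend on $\delta$. Since $\|m^N_r-\bar m_r\|\le\delta$ except with probability $O(N^{-4})$,
$$
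\mathbf E\big[\mathbf 1_{\mathcal N}\|\xi_r\|^2\big]\le2N\mathbf E\|m-\bar m\|^2+2N\delta^2\mathbf P(\mathcal N)+o(1)\le\frac{2C_1}\Lambda+2C_2\delta^2+o(1).
$$

*Conclusion.* Extend $e_\kappa$ to a bounded uniformly continuous function on $\Omega$. At good times, $e_\kappa(\sigma_{r-t}\omega)-e_\kappa(m_{r+\cdot})$ tends to zero with $\varepsilon'$. Also $\mathbf E\,e_\kappa(m_{r+\cdot})\to\int e_\kappa\,d\mu$, as in Proposition 3.3. Averaging over $t$ and using (3.4), we get
$$
\liminf\mathbf E\ell\ge\int e_\kappa\,d\mu-\kappa C_1-C_\kappa\Big(\frac{C_1}n+\frac{C_1}\Lambda+C_2\delta^2\Big)-o_{\varepsilon'}(1).
$$
The last term does not depend on $\delta$, and tends to zero with $\varepsilon'$ when the earlier parameters are fixed.

In the second line of (3.2) we have $\mathcal C_\phi\ge0$ and $N/T\le1$. Since $\phi$ is uniformly continuous,
$$\Lambda\|m_T-\bar m_T\|^2+\phi(\bar m_T)-\phi(m_T)\ge-o_\Lambda(1),\qquad\limsup\mathbb E|\phi(m^N_T)-\phi(\bar m_T)|=o_\delta(1).$$
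We insert these bounds in (3.2), and let successively $\delta\to0$, $\varepsilon'\to0$, $n,\Lambda\to\infty$, $\kappa\to0$ and $\varepsilon\to0$. ∎

**Theorem 5.2.** *Let the game be reversible or $\mathcal A$ be tame. Then $\lambda^N-\lambda=O(1/N)$, and*
$$
\sup_{\mu\in\mathfrak M}\Big(2c_-h(\mu)-\int e\,d\mu\Big)\le\liminf N(\lambda^N-\lambda)\le\limsup N(\lambda^N-\lambda)\le\sup_{\mu\in\mathfrak M}\Big(2c_+h(\mu)-\int e\,d\mu\Big).
$$
*Assume in addition that $D_{pp}H=I$, or that all Mather measures have zero entropy. Then*
$$
\lim_{N\to\infty}N(\lambda^N-\lambda)=\lambda_1:=\max_{\mu\in\mathfrak M}\Big(2h(\mu)-\int e\,d\mu\Big).
$$
*In this case, if $T_N/N\to\infty$, every limit point of $\mu^N$ is a maximizer, whatever the initial configurations. The same holds for the laws on $\Omega$ of the stationary optimal systems.*

*Proof.* Boundedness is in Proposition 4.1, and the lower bound is Proposition 2.2.

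If $T_N/N\to\infty$, equality in (1.4) gives $\frac NT\mathcal C^N_\psi=N(\lambda-\lambda^N)+o(1)$. Along any subsequence with $\mu^N\to\mu$, we have $\mu\in\mathfrak M$ by Proposition 3.3, and Proposition 5.1 gives
$$
\limsup N(\lambda^N-\lambda)\le2c_+h(\mu)-\int e\,d\mu.
$$
By tightness this proves the upper bound. Under the additional assumption the two bounds coincide, and the last inequality shows that $\mu$ is a maximizer.

For fixed $N$ the optimal system is ergodic, so $\mu^N$ tends to the stationary law as $T\to\infty$. The last claim follows by taking $T_N$ large enough. ∎

**Remark.** In the reversible case the result is explicit. By (4.6), Mather measures are the probability measures on the minimizers of $2\int|D\sqrt m|^2+\mathcal F(m)$, viewed as constant paths. At such a minimizer, let $\mathsf A=-m^{-1}\operatorname{div}(mD\,\cdot)$ and let $\mathsf K$ be the operator with kernel $K(m)$, both acting on the functions of zero mean in $L^2(m)$. The substitution $\rho=m\mathsf A^{1/2}y$ turns $Q^0$ into
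$$\int_0^\infty\big(|\dot y+\mathsf Ay|^2+\langle\mathsf A^{1/2}\mathsf K\mathsf A^{1/2}y,y\rangle\big)dt.$$
Completing the square, and taking the trace in an eigenbasis of $\mathsf A$, we find
$$
e=\operatorname{tr}\Big(\sqrt{\mathsf A^2+\mathsf A^{1/2}\mathsf K\mathsf A^{1/2}}-\mathsf A\Big),\qquad\lambda_1=-\min e.
$$
This agrees with Bogoliubov's formula [LNSS, NS].

### 5.2 Convergence of the correctors

The limit below has the same form as the vanishing discount limit of [DFIZ], except that only the selected measure appears.

**Theorem 5.3.** *Under all the assumptions of Theorem 5.2, suppose that the maximizer $\mu^*$ is unique. Let*
$$
V^*(m)=\sup\Big\{\phi(m):\ \phi\text{ is a sub-corrector and }\int\phi(m_0)\,d\mu^*=0\Big\}.
$$
*Then $V^*$ is a corrector, and $\sup_{\bf x}|v^N({\bf x})-V^*(m^N_{\bf x})+V^*(dx)|\to0$.*

*Proof.* Let the corrector $V$ be the limit of a subsequence of $v^N$. We work along this subsequence. Fix $m\in\mathcal P$ and a sub-corrector $\phi$, and start the optimal systems from configurations with $m^N_0\to m$.

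For $y\ge1$ and $T=yN$, Proposition 5.1 gives $\liminf\frac NT\mathcal C^N_\phi\ge-\lambda_1$. Since $N(\lambda^N-\lambda)\to\lambda_1$, equality in (1.4) turns this into
$$
\limsup\mathbb E(V-\phi)(m^N_{yN})\le(V-\phi)(m).
$$
We average over $y$. By Fatou's lemma and a diagonal argument, there are times $T_N$ with $T_N/N\to\infty$ and
$$
\limsup\frac1{T_N}\int_0^{T_N}\mathbb E(V-\phi)(m^N_t)\,dt\le(V-\phi)(m).
$$
By Theorem 5.2 the left side equals $\int(V-\phi)(m_0)\,d\mu^*$. Hence $V-\int V(m_0)\,d\mu^*\ge V^*$. Equality holds because $V$ is itself a sub-corrector. Finally, the normalization of $v^N$ gives $V(dx)=0$. This determines $V$, so the whole sequence converges. ∎

### 5.3 Two examples

**Theorem 5.4.** *There are two games on the circle, with Hamiltonians of the form $\frac12p^2+bp$ and satisfying the assumptions of Section 1.1, with the following properties.*

*(a) In the first, $\mathcal A$ is tame, and the stationary laws of the optimal systems converge to a Mather measure of positive entropy.*

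*(b) In the second, there is a single Mather measure $\mu$, carried by a stationary solution, and*
$$\liminf N(\lambda^N-\lambda)>2h(\mu)-\int e\,d\mu.$$

Both are constructed in the Appendix.

## 6. Appendix

### 6.1 Proof of Proposition 1.2

Let $\omega$ have period $p$. Cut a field into the pieces $\rho^{(n)}=\rho_{np+\cdot}$, which belong to the complexification of $C([0,p],\mathbb H)$. The equation $\rho=\mathcal T\rho$ becomes $\rho^{(n)}=\sum_j\mathcal T_j\rho^{(n+j)}$. By (1.3), the operators $\mathcal T_j$ are compact, with norms $O(e^{-\gamma_0p|j|})$.

The function $I-\sum_jz^j\mathcal T_j$ is holomorphic near the unit circle. By assumption it is injective, hence invertible, at one point. We apply the analytic Fredholm theorem. For small $\gamma$, there is a polynomial $q$, with roots on the unit circle, such that $q(z)(I-\sum_jz^j\mathcal T_j)^{-1}$ is holomorphic in a neighborhood of $\{|\log|z||\le2\gamma p\}$. Its Laurent coefficients are $O(e^{-2\gamma p|j|})$.

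Let $\rho$ be a Jacobi field which is $O(e^{\gamma|t|})$. Convolving its equation with these coefficients shows that $(\rho^{(n)})$ solves the scalar recurrence with characteristic polynomial $q$. Hence $\|\rho_t\|\le C(1+|t|)^{\deg q}|\rho|_\gamma$, and the orbit is tame.

A stationary orbit has every period. Take $z=-1$. By (1.3), a bounded field with $\rho_{t+p}=-\rho_t$ satisfies $2|\rho|_0\le Cp|\rho|_0$, so it vanishes if $p$ is small.

Finally, our norms are invariant under translations of $\mathbb T^d$. So translates of an orbit are tame with the same constants, and a travelling wave is treated as a stationary orbit in the moving frame. ∎

### 6.2 Embedding a finite dimensional flow

Let $d=1$ and $H=\frac12p^2+bp$. For a function $\chi$ of the measure we write $D_m\chi=\partial_x\frac{\delta\chi}{\delta m}$, and consider
$$
\partial_tm=\partial_{xx}m+\partial_x\big(m(b+D_m\chi(m))\big). \tag{6.1}
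$$

**Lemma 6.1.** *Let $\Xi^0$ be a smooth vector field on $\mathbb R^n$ and $\mathbb B$ a closed ball. There are $b$, a smooth field $\Xi$ arbitrarily close to $\Xi^0$ in $C^2(\mathbb B)$, an embedding $z\mapsto m_z$ of $\mathbb B$ onto a manifold $\mathcal M$ of smooth positive densities, and a function $\chi$ which is smooth on every $H^{-r}(\mathbb T)$, such that:*

*(i) if $\dot z=\Xi(z)$ in $\mathbb B$, then $m_{z(t)}$ solves (6.1);*

*(ii) along these solutions, the linearization of (6.1) decays exponentially in $\mathbb H$ modulo $T\mathcal M$, with uniform constants.*

*If $\Xi^0$ depends smoothly on parameters in a compact set, the approximation holds jointly in $z$ and in these parameters.*

*Proof.* For a positive density $m$, let $\mathsf g_m(\rho,\rho')=\langle\varphi,\rho'\rangle$, where $-\partial_x(m\partial_x\varphi)=\rho$. The functions $\mathsf c_j=2\sqrt2\pi j\cos2\pi jx$ and $\mathsf s_j=2\sqrt2\pi j\sin2\pi jx$ are orthonormal for $\mathsf g_1$. Put
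$$
q_j=\frac{\Xi^0_j}{4\pi j},\qquad m_z=1+\varepsilon\sum_{j=1}^n\big(z_j\mathsf c_j+b^{-1}q_j(z)\mathsf s_j\big),\qquad S(z)=\varepsilon^2\sum_{j=1}^n2\pi j\,z_jq_j(z).
$$
Define $\Xi$ by the linear system
$$
\mathsf g_{m_z}\big(\Xi\cdot D_zm_z-b\,\partial_xm_z,\ \partial_{z_i}m_z\big)=\partial_{z_i}S,\qquad1\le i\le n. \tag{6.2}
$$
After division by $\varepsilon^2$, this system converges smoothly, as $\varepsilon\to0$, to $(I+b^{-2}Dq^\top Dq)\,\Xi=\Xi^0$. So $\Xi$ is close to $\Xi^0$ if $b$ is large and then $\varepsilon$ is small.

Let $\varphi_z$ be the solution with zero mean of
$$\partial_x\big(m_z\partial_x(\varphi_z+\log m_z)\big)=\Xi\cdot D_zm_z-b\,\partial_xm_z.$$
By (6.2), $\langle\varphi_z,D_zm_z\rangle=D\chi_0$, where $\chi_0=-S-\int m_z\log m_z$. Extend $m_z$, $\varphi_z$ and $\chi_0$ smoothly from a neighborhood of $\mathbb B$ to $\mathbb R^n$.

The cosine coefficients define a linear map $m\mapsto z(m)$ with $z(m_z)=z$ on $\mathbb B$. With $|\rho|_*=\|e^\Delta\rho\|_{L^2}$ and $\Gamma>0$, set
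$$
\chi(m)=\chi_0(z)+\langle\varphi_z,m-m_z\rangle+\Gamma|m-m_z|_*^2,\qquad z=z(m).
$$
The derivative of $\chi$ at $m_z$ is $\varphi_z$, which proves (i).

A solution of the linearized equation satisfies, with $c,C$ independent of $\Gamma$,
$$
\frac d{dt}\mathsf g_m(\rho,\rho)\le-c\|\rho\|_{L^2}^2+C\mathsf g_m(\rho,\rho)-4\Gamma\big|\rho-z(\rho)\cdot D_zm_z\big|_*^2.
$$
The last seminorm vanishes only on $T\mathcal M$, and $L^2$ embeds compactly in $H^{-1}$. So for large $\Gamma$ the right side is at most $-\mathsf g_m(\rho,\rho)$ whenever $\rho$ is $\mathsf g_m$-orthogonal to $T\mathcal M$.

Since $T\mathcal M$ is invariant, we can reduce to this case at any given time by subtracting a tangent solution. Thus the $\mathsf g_m$-distance to $T\mathcal M$ decays exponentially. Parabolic smoothing gives (ii). ∎

### 6.3 Proof of Theorem 5.4

We imitate Mañé's Lagrangian associated with a vector field. Given a smooth $\mathcal G\ge0$, let
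$$
\mathcal F(m)=\int\big(H(D_m\chi)-\partial_xD_m\chi\big)dm+\mathcal G(m). \tag{6.3}
$$
Along any admissible pair,
$$
\int L(\alpha)\,dm+\mathcal F(m)+\frac d{dt}\chi(m)=\frac12\int|\alpha-b-D_m\chi|^2dm+\mathcal G(m).
$$
Suppose that (6.1) has a complete orbit in $\{\mathcal G=0\}$. Then $\lambda=0$ and $\chi$ is a sub-corrector. The set $\mathcal A$ consists of such complete orbits, and it contains all the stationary and periodic ones. We write $\chi''$ for the Hessian of $\chi$, and
$$e^\chi(m)=\int\langle\chi''(m)\partial\delta_x,\partial\delta_x\rangle\,m(dx).$$

*Proof of (a).* Let $\Xi^0$ have a suspended horseshoe in the interior of a ball of $\mathbb R^3$. By structural stability $\Xi$ has one too, say $\Sigma$. Let $\mathcal G=G_0(z)+|m-m_z|_*^4$, with $z=z(m)$, where $G_0\ge0$ vanishes exactly on $\Sigma$, and to infinite order. Periodic orbits are dense in $\Sigma$, so $\mathcal A$ is the image of the flow on $\Sigma$.

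Let $E^u$ and $E^c$ be the images in $\mathbb H$ of the unstable and flow directions. By Lemma 6.1, the linearization $\partial_t\rho=\mathcal B_t\rho$ of (6.1) decays exponentially modulo $E^u\oplus E^c$. On $E^u\oplus E^c$ its backward evolution is bounded. The Lyapunov–Perron series therefore gives an invariant splitting $\mathbb H=E^u\oplus E^c\oplus E^s$, with bounded projections and exponential decay on $E^s$.

Differentiating (6.3) twice shows that $\chi''(m_t)$ solves (2.1) with $\kappa=0$. For a Jacobi field, $\tilde v=v-\chi''\rho$ therefore satisfies
$$
-\partial_t\tilde v=\mathcal B_t^*\tilde v,\qquad\partial_t\rho=\mathcal B_t\rho+\partial_x(m\partial_x\tilde v).
$$
If the field is $O(e^{\gamma|t|})$ with $\gamma$ small, then $\tilde v$ annihilates $E^u\oplus E^s$. So $\tilde v$ is bounded by $C|\rho|_\gamma$, and then $\|\rho_t\|\le C(1+|t|)|\rho|_\gamma$. Hence $\mathcal A$ is tame.

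We now compute $e$. Completing the square in $Q^\kappa_\omega$ gives
$$
\lim_{\kappa\to0}\langle(R^\kappa_\omega-\chi'')\rho_0,\rho_0\rangle=\inf\Big\{\int_0^\infty\!\!\int|a|^2dm\,dt:\ \partial_t\rho=\mathcal B_t\rho+\partial_x(ma),\ \rho\in L^2(\mathbb R_+,\mathbb H)\Big\}.
$$
Let $f_t\ne0$ solve the adjoint equation and annihilate $E^c\oplus E^s$. Put $\Theta_t=\int_t^\infty\int|\partial_xf_r|^2dm_r\,dr$. Every competitor satisfies $\langle f_0,\rho_0\rangle=\int_0^\infty\int a\,\partial_xf\,dm\,dt$, so the infimum is at least $\langle f_0,\rho_0\rangle^2/\Theta_0$.

This bound is sharp. The corresponding multiple of $\partial_xf$ makes the components in $E^u$ and $E^s$ decay exponentially, and the component in $E^c$ converge exponentially. The latter can then be removed by a control of size $O(1/n)$ acting for a time $n$.

It follows that $e(\sigma_t\omega)=e^\chi(m_t)-\frac d{dt}\log\Theta_t$. Since $\Theta_t$ is comparable to $\|f_t\|_{\mathbb H^*}^2$,
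$$
\int e\,d\mu=\int e^\chi\,d\mu+2\lambda^u(\mu), \tag{6.4}
$$
where $\lambda^u(\mu)$ is the mean unstable Lyapunov exponent.

This exponent is the integral of a Hölder function on $\Sigma$. So the maximizers in Theorem 5.2 are the equilibrium states of a Hölder potential. On a basic hyperbolic set such a state is unique, and it is the suspension of a Gibbs measure on a subshift of finite type [BR]. On a horseshoe it has positive entropy. Theorem 5.2 gives the convergence.

*Proof of (b).* We use a figure-eight attractor, whose role for zero noise limits is discussed in [CY]. Let $\Xi^0$ be a planar field with a saddle of negative divergence and two homoclinic loops forming a figure eight. Embed it in a two-parameter family which splits the loops transversally. By the implicit function theorem, for a suitable value of the parameters, $\Xi$ also has such a figure eight $\Sigma$, and $\Sigma$ is asymptotically stable. Let $m^*$ be the image of the saddle, and $\lambda^u>0$ its unstable eigenvalue.

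By Lemma 6.1(ii), near the image of $\Sigma$, a fixed time map of (6.1) halves the distance to $\mathcal M$. Nearby orbits thus project onto pseudo-orbits of $\Xi$ with geometrically decreasing errors. So the image of $\Sigma$ is asymptotically stable in $\mathcal P$.

Choose $\mathcal G$ vanishing near this image and positive outside a compact subset of its basin. The only Mather measure is then the Dirac mass at $m^*$. The computation leading to (6.4), now without $E^c$, gives $e(m^*)=e^\chi(m^*)+2\lambda^u$.

Use the feedback $\alpha^i=b+D_m\chi(m^N)(X^i)$ up to time $T=N^2$, starting near $m^*$. By Itô's formula,
$$
\mathcal C^N_\chi=\mathbb E\int_0^T\Big(\mathcal G(m^N_t)+\frac1Ne^\chi(m^N_t)\Big)dt.
$$
By (1.8) and Gronwall's lemma, on any bounded time interval $m^N$ follows (6.1) within any fixed error, except with probability $O(N^{-4})$. By asymptotic stability, it stays in $\{\mathcal G=0\}$ up to time $T$ with probability $1-O(N^{-2})$.

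Its time-averaged law therefore converges to the only invariant measure of (6.1) in this set, which is $\delta_{m^*}$. Hence $\frac NT\mathcal C^N_\chi\to e^\chi(m^*)$, and (1.4) gives
$$
\liminf N(\lambda^N-\lambda)\ge-e^\chi(m^*)=-e(m^*)+2\lambda^u>-e(m^*).\qquad∎
$$
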